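\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\reweigh}{\textsc{Reweigh}}
\newcommand{\spread}{\textsc{Spread}}
\newcommand{\fillup}{\textsc{Fill}}
\newcommand{\respond}{\textsc{Respond}}
\newcommand{\INPUT}{\item[{\bf Input:}]}
\newcommand{\OPT}{\texttt{OPT}}
\newcommand{\ALG}{\texttt{ALG}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\O}{\mathcal{O}}

\title{Combinatorial Auctions in Optimally Few Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of polynomial communication are needed to allocate $m$ items efficiently among bidders with private valuations. Our main result is a deterministic $r$-round protocol with approximation ratio $\O(m^{1/(2r+1)})$ for XOS bidders and $\O(m^{1/(2r+1)}\log m)$ for subadditive bidders. For $r\ge 2$ the previous bound was $\tilde{\O}(r\, m^{1/(r+1)})$, due to Dobzinski, Nisan and Oren. The new exponent matches a lower bound of Assadi, which settles the optimal exponent for every fixed number of rounds. For XOS bidders we also obtain a $1-1/e-\epsilon$ fraction of the optimal welfare in $\O(\log m/\log\log m)$ rounds, for every constant $\epsilon>0$. Neither this fraction nor the order of the number of rounds can be improved.
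\end{abstract}

\section{Introduction}

In a combinatorial auction, $m$ items are divided among $n$ bidders so as to maximize the sum of the bidders' values. A valuation assigns a number to each of the $2^m$ bundles, so bidders cannot simply report it. With polynomial communication and unlimited interaction, the problem is well understood for complement-free bidders. One can obtain half of the optimal welfare for subadditive valuations and a $1-1/e$ fraction for XOS valuations~\cite{DS06,Fei09}. For XOS valuations, any larger constant requires exponential communication~\cite{DNS10}.

These algorithms solve a linear program through a long sequence of price announcements and replies. In a large market each such exchange is slow, and one would like to use only a few. Dobzinski, Nisan and Oren~\cite{DNO14} formalized this by counting \emph{rounds}, in each of which all bidders speak at once. They proved that one round cannot give a ratio better than roughly $m^{1/4}$. On the positive side, they obtained ratio $\tilde\O(m^{1/3})$ in one round and $\tilde\O(r\,m^{1/(r+1)})$ in $r$ rounds. The model has since been studied for matching markets~\cite{ANRW15,BO17} and for two bidders~\cite{BMW18}.

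The strongest lower bound is due to Assadi~\cite{Ass17}. It applies to randomized protocols with polynomial communication, already for XOS bidders. For every fixed $r\ge1$ and $\delta>0$, no $r$-round protocol has ratio $\O(m^{1/(2r+1)-\delta})$, and a constant ratio requires $\Omega(\log m/\log\log m)$ rounds. This determines the exponent for $r=1$ only. With two rounds the answer was known to lie between $m^{1/5}$ and $m^{1/3}$, and to our knowledge the gap has remained open for every $r\ge2$.

A parallel literature on the adaptive complexity of submodular maximization~\cite{BS18,BBS18} has produced fast algorithms for matroid constraints~\cite{BRS19,CQ19,ENV19}. For \emph{submodular} bidders these yield a $1-1/e-\epsilon$ fraction of the welfare in $\O(\log^2(nm))$ rounds. They rely on value queries, however, and for XOS bidders polynomially many value queries cannot give ratio $m^{1/2-\delta}$~\cite{MSV08}.
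\begin{center}
\emph{What is the best approximation to the welfare that $r$ rounds of interaction allow?}
\end{center}

\paragraph{Main result.} We show that Assadi's exponent is the right one. For every $r\ge 1$, the deterministic protocol \reweigh\ uses $r$ rounds of polynomial communication and has ratio
\[
18\cdot\min\bigl\{n^{1/(2r)},\ m^{1/(2r+1)}\bigr\}
\]
for XOS bidders, and $\O(\log m)$ times this for subadditive bidders (Theorem~\ref{thm:tradeoff}). Thus $r$ rounds give the exponent for which the earlier protocol needs $2r$. With a different response rule for the bidders, the same protocol obtains a $1-1/e-\epsilon$ fraction of the welfare for XOS bidders in $\O(\log m/\log\log m)$ rounds (Theorem~\ref{thm:constant}). By~\cite{DNS10,Ass17}, this is optimal in both approximation and rounds. The cited lower bounds are used only for these optimality statements.

\paragraph{Technical overview.} We start from the \textsc{Sieve} procedure of Balkanski, Breuer and Singer~\cite{BBS18}, which builds on adaptive sampling~\cite{BS18}. \textsc{Sieve} draws a random block in which each element has low probability of appearing. Either the block is valuable, or its failure shows that many candidates can be discarded while much of an optimal solution survives. We run such a sieve at every item, and the candidates are the bidders competing for it.

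Each item keeps a weight $y_i$ for each bidder $i$. The bidder proposes a random bundle that contains the item with probability at most $Ky_i$, where $K$ is about the target ratio. Suppose that the proposals do not combine into a good allocation. Then two things hold for a typical item of the optimal solution. First, its optimal owner requests it with probability close to $Ky_i$, because an owner who declines to do so has found comparable value elsewhere. Second, the total demand for the item is $\O(1/K)$, because items in greater demand would themselves yield a good allocation. The owner's share of the demand is therefore about $K^2y_i$. Taking these shares as the new weights gains a factor of about $K^2$ per round. This squared gain is the source of the exponent $1/(2r)$, and a matching for the bidders with small bundles turns $n^{1/(2r)}$ into $m^{1/(2r+1)}$.

Two further ingredients keep the loss to an absolute constant. We cut items into value slices, so that low bids do not congest valuable items. We also let each bidder maximize an entropy-like function, which bounds the average shortfall of its requests on a logarithmic scale.

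Several of these tools have a history. Reweighting in place of discarding goes back to Clarkson~\cite{Cla95}. Alternating between an entropic step for the bidders and a normalization for the items is in the spirit of Sinkhorn scaling, information projections and proportional response~\cite{Sin64,Csi75,WZ07}. Bidders that report clauses maximizing a concave function of their marginals appear in~\cite{BMW18}. Giving each item to the highest sampled clause is the usual rounding for XOS valuations~\cite{DNS10,DS06}. Our second rule is a version of continuous greedy~\cite{Von08} with multiplicatively limited steps, a device also used in~\cite{ENV19}.

\paragraph{Paper organization.} Section~\ref{sec:protocol} presents the protocol. Section~\ref{sec:spread} analyzes the response rule that gives the tradeoff, and Section~\ref{sec:fill} the rule that gives $1-1/e-\epsilon$. Appendix~\ref{sec:discussion} states what remains open.

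\paragraph{Preliminaries.} Let $M$ be the set of items. Each valuation $v_i:2^M\to\R_+$ is monotone with $v_i(\emptyset)=0$, and its nonzero values lie in $[1,2^B]$ for a known $B$. We fix an optimal allocation $(O_1,\dots,O_n)$ and write $\OPT=\sum_i v_i(O_i)$. We assume $\OPT\geq 1$, since otherwise $\OPT=0$. A protocol has \emph{ratio} $\alpha$ if its welfare is at least $\OPT/\alpha$. Logarithms are natural.

For $a\in\R_+^M$ write $a(S)=\sum_{j\in S}a_j$. We call $a$ a \emph{clause} of $v$ if $a(S)\le v(S)$ for all $S\subseteq M$. A valuation is \emph{$\beta$-XOS} if every $S$ has a clause $a$ with $a(S)\ge v(S)/\beta$. The case $\beta=1$ is the class XOS, which contains all submodular valuations. Every subadditive valuation, meaning one with $v(S\cup S')\le v(S)+v(S')$, is $\O(\log m)$-XOS~\cite{Dob07,BR11}. It is also $m$-XOS, by taking the best single item of $S$. Throughout, all bidders are $\beta$-XOS for some $1\le\beta\le m$.

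\paragraph{Rounds.} We use the model of~\cite{DNO14,Ass17}. In each round all bidders simultaneously broadcast a message, which may depend on the sender's valuation and on all earlier rounds. After the last round a planner chooses an allocation from the transcript alone. Communication is \emph{polynomial} if the transcript has $\mathrm{poly}(n,m,B)$ bits. Local computation is unrestricted.

\section{The \reweigh\ Protocol}\label{sec:protocol}

We first rewrite welfare maximization as a coverage problem. Fix $\epsilon\in(0,1/10]$. Let $\lambda_0=0$ and $\lambda_\ell=\epsilon m^{-2}(1+\epsilon)^{\ell-1}$ for $1\le\ell\le d$, where $d$ is the largest index with $\lambda_d\le 2^B$. Then $d=\O(\epsilon^{-1}(B+\log(m/\epsilon)))$. The set of \emph{slices} is $\Omega=M\times[d]$, and slice $(j,\ell)$ has measure $\mu(j,\ell)=\lambda_\ell-\lambda_{\ell-1}>0$. A \emph{grid clause} is a clause $a$ with entries in $\{\lambda_0,\dots,\lambda_d\}$. It covers the set
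\[
C(a)=\{(j,\ell)\in\Omega:\lambda_\ell\le a_j\},
\]
whose measure is $a(M)$.

Let $P_i$ be the set of $x\in[0,1]^\Omega$ such that $x\le\E[\one_{C(a)}]$ for some distribution over grid clauses $a$ of $v_i$. This is a down-closed polytope. By Carath\'eodory's theorem, the distribution can be supported on at most $|\Omega|+1$ clauses, which we call a \emph{certificate} for $x$. For a profile $x=(x_1,\dots,x_n)$, define its \emph{load} and its \emph{truncated value} by
\[
L_x(\omega)=\sum_{i=1}^n x_i(\omega),\qquad W(x)=\sum_{\omega\in\Omega}\mu(\omega)\min\{1,L_x(\omega)\}.
\]

The protocol maintains a public weight $y_i^t(\omega)>0$ for each bidder and slice. In each round the bidder picks a point of $P_i$ with a subroutine \respond, which we leave unspecified in this section. The \emph{singleton clause} of bidder $i$ for item $j$ places on $j$ the largest $\lambda_\ell\le v_i(\{j\})$, and is zero elsewhere. It is a clause by monotonicity.

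\begin{algorithm}[H]
\caption{\reweigh}
\begin{algorithmic}
\INPUT number of rounds $r$, parameters $N\ge1$ and $\gamma,\eta>0$, subroutine \respond
\STATE $y_i^1(\omega)\leftarrow 1/N$ for all $i$ and $\omega$
\FOR{$t=1$ to $r$}
\STATE each bidder $i$ computes $x_i^t\in P_i$ using \respond
\STATE it broadcasts a certificate for $x_i^t$ and the integers $k_i^t(\omega)=\lfloor x_i^t(\omega)/(\eta\, y_i^t(\omega))\rfloor$
\STATE if $t=1$, the same message also contains its $m$ singleton clauses
\STATE everyone computes, slice by slice,
\[
\hat x_i^t\leftarrow\eta\, y_i^t k_i^t,\qquad \hat L^t\leftarrow\sum_{i=1}^n\hat x_i^t,\qquad y_i^{t+1}\leftarrow\frac{y_i^t+\gamma\hat x_i^t}{1+\gamma\hat L^t}
\]
\ENDFOR
\STATE the planner picks one broadcast clause $a_i$ per bidder to maximize $\ALG:=\sum_{j\in M}\max_i a_{ij}$
\RETURN the allocation giving each item $j$ to a bidder with the largest $a_{ij}$
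\end{algorithmic}
\end{algorithm}

The welfare of the output is at least $\ALG$, since each $a_i$ is a clause of $v_i$. The rounding to $\hat x_i^t$ serves only to keep messages short, and it satisfies $x_i^t-\eta y_i^t\le\hat x_i^t\le x_i^t$.

Call a profile $x\geq 0$ \emph{reported} if each $x_i$ is at most $\E[\one_{C(a)}]$ for some distribution over the clauses that bidder $i$ has broadcast. Each $x^t$ is reported. So is every average of reported profiles, and every nonnegative profile below a reported one. The next lemma relates both $\ALG$ and $\OPT$ to coverage. Its proof is routine and appears in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:coverage}
\begin{enumerate}
\item[(a)] Every reported profile $x$ satisfies
\[
\ALG\ \ge\ \sum_\omega\mu(\omega)\bigl(1-e^{-L_x(\omega)}\bigr)\ \ge\ (1-1/e)\,W(x).
\]
\item[(b)] There are grid clauses $a_i^\star$ of $v_i$, supported on $O_i$, such that the pairwise disjoint sets $T_i=C(a_i^\star)$ have a union $T$ with $\mu(T)\ge(1-2\epsilon)\OPT/\beta$.
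\end{enumerate}
\end{lemma}

We keep these sets fixed, and call $i$ the \emph{owner} of the slices in $T_i$. Both analyses rest on the following limit on how much a weight can grow.

\begin{lemma}\label{lem:weights}
For every slice $\omega$, every $1\le t\le r+1$ and every set $I$ of at most $N$ bidders, $\sum_{i\in I}y_i^t(\omega)\le1$. Consequently, every bidder $i$ satisfies
\[
\sum_{s<t}\log\Bigl(1+\gamma\frac{\hat x_i^s(\omega)}{y_i^s(\omega)}\Bigr)\ \le\ \log N+\sum_{s<t}\log\bigl(1+\gamma\hat L^s(\omega)\bigr).
\]
\end{lemma}
\begin{proof}
The first claim holds for $t=1$. It is preserved by the update because $\sum_{i\in I}(y_i^t+\gamma\hat x_i^t)\le1+\gamma\hat L^t$. Taking $I=\{i\}$ gives $y_i^t\le1$, and unrolling the update gives
\[
y_i^t=\frac1N\prod_{s<t}\frac{1+\gamma\hat x_i^s/y_i^s}{1+\gamma\hat L^s}.
\]
The second claim follows by taking logarithms.
\end{proof}

The lemma does not need $N\ge n$, and the protocol does not need to know $I$. This is what allows bounds that are independent of the number of bidders.

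\section{The \spread\ Subroutine}\label{sec:spread}

In this section we run \reweigh\ with
\[
K=4N^{1/(2r)},\qquad\gamma=K,\qquad\eta=1/K,\qquad \epsilon=1/10,
\]
and with the following response rule. It rewards a bidder for requesting a slice at a rate that decreases as the request grows relative to the bidder's weight.

\begin{algorithm}[H]
\caption{\spread}
\begin{algorithmic}
\INPUT bidder $i$, round $t$
\RETURN a maximizer $x_i^t$ over $x\in P_i$ of
\[
G(x)=\sum_{\omega\in\Omega}\mu(\omega)\int_0^{x(\omega)}\Bigl(2\log K-\log\Bigl(1+\frac{Ku}{y_i^t(\omega)}\Bigr)\Bigr)\,du
\]
\end{algorithmic}
\end{algorithm}

The partial derivatives of $G$ at $x_i^t$ are $\mu(\omega)q_i^t(\omega)$, where
\[
q_i^t(\omega):=2\log K-\log\Bigl(1+\frac{Kx_i^t(\omega)}{y_i^t(\omega)}\Bigr).
\]
We call $q_i^t$ the \emph{shortfall}. It measures, on a logarithmic scale, how far the request is below roughly $Ky_i^t$. The shortfall is nonnegative. Indeed, if $q_i^t(\omega)<0$ then $x_i^t(\omega)>0$, and slightly decreasing this coordinate would increase $G$ within $P_i$. Hence
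\begin{equation}\label{eq:range}
0\le q_i^t\le2\log K\qquad\text{and}\qquad x_i^t\le Ky_i^t.
\end{equation}

\subsection{The approximation}

The goal is to show that the protocol competes with any $N$ of the bidders in the optimal solution.

\begin{lemma}\label{lem:main}
For every set $I$ of at most $N$ bidders, $\sum_{i\in I}\mu(T_i)\le13\,N^{1/(2r)}\cdot\ALG$.
\end{lemma}

Write $\bar x=\frac1r\sum_{t=1}^r x^t$ and $\bar q_i=\frac1r\sum_{t=1}^r q_i^t$. The proof has two parts. We first bound the total shortfall of the owners by the value of the reported profiles. We then show that each owned slice has either a large shortfall or a large load.

\subsubsection{The total shortfall of the owners is small}

\begin{lemma}\label{lem:shortfall}
For every round $t$ and every set $I$ of at most $N$ bidders,
\[
\sum_{i\in I}\sum_{\omega\in T_i}\mu(\omega)\,q_i^t(\omega)\le K\cdot W(x^t).
\]
\end{lemma}
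\begin{proof}
We drop the superscript $t$. The point $\one_{T_i}$ lies in the convex set $P_i$, over which $x_i$ maximizes $G$. Therefore $\langle\nabla G(x_i),\one_{T_i}-x_i\rangle\le0$, that is,
\[
\sum_{\omega\in T_i}\mu(\omega)q_i(\omega)\le\sum_{\omega\in\Omega}\mu(\omega)\,x_i(\omega)q_i(\omega).
\]
It remains to prove that $\sum_{i\in I}x_iq_i\le K\min\{1,L_x\}$ at each slice.

By~\eqref{eq:range} and $2\log K\le K$, the sum is at most $KL_x$. For the other bound, if $x_i>0$ then $q_i\le\log(Ky_i/x_i)$. Since $\log z\le z$, this gives $x_iq_i\le Ky_i$, which also holds when $x_i=0$. By Lemma~\ref{lem:weights}, the sum over $i\in I$ is at most $K$.
\end{proof}

\subsubsection{A slice with small load has a large shortfall}

This is the sieving step. If the load and the shortfall were both small, the weight of the bidder would grow by a factor of order $K^2$ per round and would end above $1$.

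\begin{lemma}\label{lem:dichotomy}
For every bidder $i$ and slice $\omega$, either $L_{\bar x}(\omega)>1/K$ or $\bar q_i(\omega)\geq 1$.
\end{lemma}
\begin{proof}
We omit $\omega$ and assume $L_{\bar x}\le1/K$. Our choice of $\gamma$ and $\eta$ gives $\gamma\hat x_i^t/y_i^t=\lfloor Kx_i^t/y_i^t\rfloor$. Since $1+\lfloor z\rfloor\ge(1+z)/2$ for $z\ge0$,
\[
\log\bigl(1+\gamma\hat x_i^t/y_i^t\bigr)\ge2\log K-q_i^t-\log2.
\]
Next, $\hat L^t\le L_{x^t}$, so concavity of the logarithm gives
\[
\sum_{t=1}^r\log(1+\gamma\hat L^t)\le r\log(1+KL_{\bar x})\le r\log2.
\]
Substituting both bounds in Lemma~\ref{lem:weights}, with $t=r+1$, yields
\[
2r\log K-r\bar q_i-r\log2\le\log N+r\log2.
\]
As $2r\log K=\log N+4r\log2$, we get $\bar q_i\ge2\log2>1$.
\end{proof}

\subsubsection{Combining the two bounds}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $W^\star=\ALG/(1-1/e)$. By Lemma~\ref{lem:coverage}(a), each of $W(x^1),\dots,W(x^r)$ and $W(\bar x)$ is at most $W^\star$. The slices with $L_{\bar x}>1/K$ have total measure at most $KW(\bar x)\le KW^\star$.

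By Lemma~\ref{lem:dichotomy}, every other slice in $T_i$ has $\bar q_i\ge1$. Shortfalls are nonnegative, so over all $i\in I$ these slices have total measure at most
\[
\sum_{i\in I}\sum_{\omega\in T_i}\mu(\omega)\bar q_i(\omega)\le KW^\star,
\]
where we averaged Lemma~\ref{lem:shortfall} over the rounds. Altogether,
\[
\sum_{i\in I}\mu(T_i)\le2KW^\star=\frac{8}{1-1/e}\,N^{1/(2r)}\ALG\le13\,N^{1/(2r)}\ALG.\qedhere
\]
\end{proof}

\subsection{The communication is polynomial}\label{sec:comm}

A message contains at most $|\Omega|+1+m$ grid clauses, each described by $m$ indices in $\{0,\dots,d\}$. It also contains $|\Omega|=md$ integers $k_i^t(\omega)$, which are at most $K/\eta=K^2$ by~\eqref{eq:range}. The weights are determined by the transcript and are never sent. We will take $N\le m$, so each message has $\mathrm{poly}(m,B)$ bits.

\subsection{Main result for \reweigh\ with \spread}

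\begin{theorem}\label{thm:tradeoff}
Let $r\ge1$ and $N=\min\{n,m^{2r/(2r+1)}\}$. For $\beta$-XOS bidders, \reweigh\ with \spread\ is a deterministic $r$-round protocol with polynomial communication and ratio
\[
18\beta\cdot\min\bigl\{n^{1/(2r)},\ m^{1/(2r+1)}\bigr\}.
\]
In particular, the ratio is $\O(m^{1/(2r+1)})$ for XOS bidders and $\O(m^{1/(2r+1)}\log m)$ for subadditive bidders.
\end{theorem}
\begin{proof}
Let $\sigma=N^{1/(2r)}$, which is the minimum in the statement. If $N=n$, then Lemma~\ref{lem:main} applied to all bidders gives $\mu(T)\le13\sigma\ALG$.

Otherwise $\sigma=m^{1/(2r+1)}$ and $N=m/\sigma$. Let $I=\{i:|O_i|>\sigma\}$. The bundles $O_i$ are disjoint, so $|I|\le N$, and Lemma~\ref{lem:main} gives $\sum_{i\in I}\mu(T_i)\le13\sigma\ALG$. Each bidder $i\notin I$ with $O_i\ne\emptyset$ has an item $j_i\in O_i$ with $a^\star_{ij_i}\ge\mu(T_i)/\sigma$. Its singleton clause for $j_i$ is at least this large. The items $j_i$ are distinct and the planner may pick these clauses, so $\sum_{i\notin I}\mu(T_i)\le\sigma\ALG$.

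In both cases $\mu(T)\le14\sigma\ALG$. By Lemma~\ref{lem:coverage}(b), $\mu(T)\ge0.8\,\OPT/\beta$. Hence $\OPT\le17.5\,\beta\sigma\ALG$.
\end{proof}

Together with~\cite{Ass17}, this shows that for every fixed $r$ the optimal exponent of $m$ is exactly $1/(2r+1)$, for both XOS and subadditive bidders.

\section{The \fillup\ Subroutine}\label{sec:fill}

Theorem~\ref{thm:tradeoff} gives a constant ratio once $r$ is of order $\log m$. To use fewer rounds and reach $1-1/e-\epsilon$, we let the rounds cooperate. Each round supplies a $1/r$ share of the final fractional solution, and bidders discount the slices that are already covered. Set
\[
N=\max\{16,\min\{n,m\}\},\qquad r=\Bigl\lceil\max\Bigl\{\frac4{\epsilon^6},\ \frac{4\log N}{\epsilon\log\log N}\Bigr\}\Bigr\rceil,
\]
\[
K=\lfloor\epsilon r\rfloor,\qquad\gamma=\epsilon^2,\qquad\eta=1/\lceil2^{B+1}m^2/\epsilon\rceil.
\]
The \emph{accumulated load} and the \emph{residual measure} at the start of round $t$ are
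\[
\Lambda^t(\omega)=\frac1r\sum_{s<t}\hat L^s(\omega),\qquad\mu^t(\omega)=\mu(\omega)e^{-\Lambda^t(\omega)}.
\]
Both are determined by the transcript.

\begin{algorithm}[H]
\caption{\fillup}
\begin{algorithmic}
\INPUT bidder $i$, round $t$
\RETURN a maximizer $x_i^t$ of $\sum_\omega\mu^t(\omega)x(\omega)$ over all $x\in P_i$ with $x\le Ky_i^t$
\end{algorithmic}
\end{algorithm}

\subsection{The approximation}

A slice $\omega\in T_i$ is \emph{saturated} in round $t$ if its owner requests it at the cap, that is, $x_i^t(\omega)=Ky_i^t(\omega)$. Let $S^t\subseteq T$ be the set of saturated slices. We show that a round loses nothing against $T$ except for $S^t$, and then that saturation is rare.

\subsubsection{Each round competes with the unsaturated slices}

Let $F_t=\sum_\omega\mu(\omega)(1-e^{-\Lambda^t(\omega)})$. Then $F_1=0$. Also $F_{r+1}\le\ALG$, by Lemma~\ref{lem:coverage}(a) applied to the reported profile $\frac1r\sum_t\hat x^t$.

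\begin{lemma}\label{lem:gain}
In every round $t$,
\[
F_{t+1}-F_t\ge\frac{1-\epsilon}r\Bigl((1-\epsilon)\mu(T)-F_t-\mu^t(S^t)\Bigr).
\]
\end{lemma}
\begin{proof}
Let $I=\{i:O_i\ne\emptyset\}$, so that $|I|\le N$, and fix $i\in I$. On $T_i\setminus S^t$ the cap is not tight. Thus for small $\theta>0$ the point $(1-\theta)x_i^t+\theta\one_{T_i\setminus S^t}$ lies in $P_i$ and respects the cap. The optimality of $x_i^t$ gives
\begin{equation}\label{eq:unsat}
\sum_\omega\mu^t(\omega)x_i^t(\omega)\ge\mu^t(T_i\setminus S^t).
\end{equation}

Let $Z=\sum_{i\in I}\hat x_i^t$. By Lemma~\ref{lem:weights}, at every slice we have $Z\le K\le\epsilon r$ and $Z\ge\sum_{i\in I}x_i^t-\eta$. Using $\hat L^t\ge Z$, the inequality $1-e^{-z}\ge(1-\epsilon)z$ for $z\in[0,\epsilon]$, and then~\eqref{eq:unsat}, we obtain
\begin{align*}
F_{t+1}-F_t=\sum_\omega\mu^t(\omega)\bigl(1-e^{-\hat L^t(\omega)/r}\bigr)
&\ge\frac{1-\epsilon}r\sum_\omega\mu^t(\omega)Z(\omega)\\
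&\ge\frac{1-\epsilon}r\Bigl(\mu^t(T)-\mu^t(S^t)-\eta\,\mu(\Omega)\Bigr).
\end{align*}
By the definition of $F_t$, we have $\mu^t(T)\ge\mu(T)-F_t$. Finally, $\mu(\Omega)\le m2^B$, and $\mu(T)\ge1/(2m)$ by Lemma~\ref{lem:coverage}(b). Hence $\eta\,\mu(\Omega)\le\epsilon/(2m)\le\epsilon\mu(T)$.
\end{proof}

\subsubsection{Saturation is rare}

\begin{lemma}\label{lem:rare}
$\sum_{t=1}^r\mu^t(S^t)\le4\epsilon r\,\mu(T)$.
\end{lemma}
\begin{proof}
We begin with the parameters. Since $K\ge\epsilon r/2$ and $r\ge4\epsilon^{-6}$, we have $\gamma K\ge\epsilon^3r/2\ge\sqrt r$. Since $r\ge4\log N/\log\log N\ge\sqrt{\log N}$, we have $\log r\ge\frac12\log\log N$. The quantity $g:=\log(1+\gamma K)\geq\frac12\log r$ therefore satisfies
\begin{equation}\label{eq:params}
g\ge1\qquad\text{and}\qquad\epsilon r\cdot g\ge\frac{4\log N}{\log\log N}\cdot\frac{\log\log N}{4}=\log N.
\end{equation}

Fix $\omega\in T_i$, and let $t^\star\le r$ be the last round with $\Lambda^{t^\star}(\omega)\le\log(1/\epsilon)$. It exists because $\Lambda^1=0$. In later rounds $\mu^t(\omega)\le\epsilon\mu(\omega)$, so those rounds contribute at most $\epsilon r\mu(\omega)$ to the sum. Round $t^\star$ contributes at most $\mu(\omega)\le\epsilon r\mu(\omega)$.

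Let $h$ be the number of rounds $s<t^\star$ in which $\omega$ is saturated. As $K/\eta$ is an integer, $\hat x_i^s(\omega)=Ky_i^s(\omega)$ in each of them. Lemma~\ref{lem:weights} and $\log(1+z)\le z$ give
\[
h\,g\le\log N+\gamma\sum_{s<t^\star}\hat L^s(\omega)=\log N+\epsilon^2r\,\Lambda^{t^\star}(\omega)\le\log N+\epsilon r.
\]
By~\eqref{eq:params}, $h\le2\epsilon r$. In total $\omega$ contributes at most $4\epsilon r\mu(\omega)$, and we sum over $\omega\in T$.
\end{proof}

\subsection{Main result for \reweigh\ with \fillup}

\begin{theorem}\label{thm:constant}
Let $\epsilon\in(0,1/10]$ be a constant and $N=\max\{16,\min\{n,m\}\}$. For $\beta$-XOS bidders, \reweigh\ with \fillup\ is a deterministic protocol with polynomial communication that uses
\[
\O\Bigl(\epsilon^{-6}+\frac{\log N}{\epsilon\log\log N}\Bigr)
\]
rounds and obtains welfare at least $(1-1/e-8\epsilon)\,\OPT/\beta$.
\end{theorem}
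\begin{proof}
Let $c=(1-\epsilon)/r$ and $D_t=(1-\epsilon)\mu(T)-F_t$. Lemma~\ref{lem:gain} states that $D_{t+1}\le(1-c)D_t+c\,\mu^t(S^t)$. Iterating this and applying Lemma~\ref{lem:rare},
\[
D_{r+1}\le(1-c)^r\mu(T)+\frac1r\sum_{t=1}^r\mu^t(S^t)\le\bigl(e^{-(1-\epsilon)}+4\epsilon\bigr)\mu(T)\le(1/e+5\epsilon)\mu(T).
\]
With Lemma~\ref{lem:coverage}(b) we conclude that
\[
\ALG\ge F_{r+1}\ge(1-1/e-6\epsilon)\mu(T)\ge(1-1/e-8\epsilon)\,\OPT/\beta.
\]
The communication is bounded as in Section~\ref{sec:comm}. The integers $k_i^t(\omega)$ are now at most $K/\eta$, so each has $\O(B+\log(mr/\epsilon))$ bits.
\end{proof}

Together with~\cite{Ass17}, this shows that for XOS bidders every constant fraction of the welfare below $1-1/e$ takes $\Theta(\log m/\log\log m)$ rounds.

\appendix

\section{Further Remarks on the Model and on Open Questions}\label{sec:discussion}

Our results concern communication only. We do not claim that the protocols are truthful, or that the bidders can compute their responses in polynomial time.

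For subadditive bidders, passing to clauses costs a factor $\O(\log m)$. This does not affect the exponent in Theorem~\ref{thm:tradeoff}, but it means that Theorem~\ref{thm:constant} gives ratio $\O(\log m)$ for this class. We leave open how many rounds subadditive bidders need for a constant ratio. For fixed $r$, we also do not determine the lower-order factors that multiply $m^{1/(2r+1)}$.

\section{Deferred Proof from Section~\ref{sec:protocol}}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:coverage}]
(a) For any grid clauses $a_1,\dots,a_n$, the slices of item $j$ in $\bigcup_iC(a_i)$ are those with $\lambda_\ell\le\max_ia_{ij}$. Their measures telescope, so
\[
\mu\Bigl(\bigcup_iC(a_i)\Bigr)=\sum_{j\in M}\max_ia_{ij}.
\]
Since $x$ is reported, we can draw each $a_i$ independently from the broadcast clauses of bidder $i$ so that $\Pr[\omega\in C(a_i)]\ge x_i(\omega)$ for all $\omega$. Slice $\omega$ is then covered with probability at least
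\[
1-\prod_i\bigl(1-x_i(\omega)\bigr)\ge1-e^{-L_x(\omega)}.
\]
The planner's choice is at least as good as the expectation of this random choice, which proves the first inequality. The second follows from $1-e^{-z}\ge(1-1/e)\min\{1,z\}$ for $z\ge0$.

(b) If $v_i(O_i)=0$, take $a_i^\star=0$. Otherwise $v_i(O_i)\ge1$, and we take a clause $a$ with $a(O_i)\ge v_i(O_i)/\beta$. Define $a_i^\star$ by setting the entries outside $O_i$ to zero and rounding the others down to the grid. Lowering entries preserves the property of being a clause.

Every entry satisfies $a_j\le v_i(\{j\})\le2^B$. So an entry that is at least $\lambda_1$ shrinks by a factor of at most $1+\epsilon$, and any other entry loses less than $\epsilon/m^2$. Since $v_i(O_i)/\beta\ge1/m$,
\[
\mu(T_i)=a_i^\star(O_i)\ge(1-\epsilon)\frac{v_i(O_i)}\beta-\frac\epsilon m\ge(1-2\epsilon)\frac{v_i(O_i)}\beta.
\]
The sets $T_i\subseteq O_i\times[d]$ are pairwise disjoint, and summing over $i$ completes the proof.
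\end{proof}

\end{document}
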